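\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Inn}{\mathrm{Inn}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\AGL}{\mathrm{AGL}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}

\begin{document}

\begin{center}
{\Large\textbf{Regular origamis with any given Veech group of finite index and Hurwitz curves with any given field of moduli}}
\end{center}
\begin{center}
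Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that every subgroup of finite index in $\SL_2(\ZZ)$ is the Veech group of infinitely many regular origamis, which can be chosen to have the largest number of translations that their genus allows. The same construction shows that every number field is the field of moduli of infinitely many Hurwitz curves, and of infinitely many regular dessins of each hyperbolic type. The first result settles the arithmetic case of the realisation problem for Veech groups. Ellenberg and McReynolds had realised the subgroups of finite index in $\Gamma(2)$ that contain $-I$.
\end{abstract}

\section{Introduction}

An {\em origami} is a connected closed surface assembled from finitely many unit squares, where translations are used to glue each right side to a left side and each top side to a bottom side. The corners of the squares become the {\em vertices} of the origami. The cone angle at a vertex is a multiple of $2\pi$, and the vertex is {\em singular} if this angle exceeds $2\pi$. An origami is {\em regular} if the translations of the surface that permute the squares do so transitively. An origami of genus $g\ge 2$ has at most $4g-4$ translations, and the regular origamis with cone angle $4\pi$ attain this bound \cite{SW1}.

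A homeomorphism of an origami is {\em affine} if it permutes the singular vertices and elsewhere has the form $v\mapsto Av+t$ in flat coordinates. The matrix $A$ is its {\em derivative}. The derivatives form the {\em extended Veech group} of the origami, and those of positive determinant form its {\em Veech group}.

A {\em regular dessin of type} $(a,b,c)$ is a Galois covering $X\to\mathbb{P}^1(\mathbb{C})$ of compact Riemann surfaces which has ramification indices $a,b,c$ over $0,1,\infty$ and is unramified elsewhere. The regular dessins of type $(q,2,p)$ are the orientable rotary maps of type $\{p,q\}$. A type is {\em hyperbolic} if $1/a+1/b+1/c<1$, and for the type $(2,3,7)$ the curve $X$ is called a {\em Hurwitz curve}. Dessins are defined over $\overline{\QQ}\subset\mathbb{C}$, so the group $G_\QQ=\mathrm{Gal}(\overline{\QQ}/\QQ)$ permutes their isomorphism classes. The fixed field of the stabiliser of a dessin, or of a curve, is its {\em field of moduli}.

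Much of the work on Veech groups of origamis concerns one of the following tasks:
\begin{itemize}
\setlength{\itemsep}{0pt}
\item computing the Veech group of a given origami;
\item describing the Veech groups that occur for given cone angles;
\item finding an origami with a given Veech group.
\end{itemize}

Our subject is the last of these. It is the arithmetic case of the problem of deciding which Fuchsian groups are Veech groups (see \cite{HMSZ}), and it comes down to the following question, recorded as open in \cite{SW2}.

\begin{question}
\label{que:main}
Is every subgroup of finite index in $\SL_2(\ZZ)$ the Veech group of an origami?
\end{question}

Schmith\"usen \cite{Sch2} realised a large family of congruence subgroups. The strongest earlier result known to us is due to Ellenberg and McReynolds \cite{EM}, who realised every subgroup of finite index in the principal congruence subgroup $\Gamma(2)$ that contains $-I$. We answer the question in full, with control over the symmetry of the origami, its cone angles and its orientation-reversing maps.

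\begin{theorem}
\label{the:veech}
Let $\Gamma$ be a subgroup of finite index in $\GL_2(\ZZ)$. Then there are infinitely many regular origamis whose extended Veech group is $\Gamma$. They can be chosen to have cone angle $4\pi$, and hence $4g-4$ translations, where $g$ is the genus.
\end{theorem}

There is a parallel question with $G_\QQ$ in place of $\SL_2(\ZZ)$: which number fields are fields of moduli of regular dessins? The classical families have abelian fields of moduli (see \cite{JW}), and some pure radical extensions of $\QQ$ were realised in \cite{Her,HQ}. Gonz\'alez-Diez and Jaikin-Zapirain \cite{GJ} proved that $G_\QQ$ acts faithfully on the regular dessins of each hyperbolic type (for Hurwitz curves see also \cite{Kuc}). This says that the fields of moduli generate $\overline{\QQ}$, but not which fields they are. We show that all number fields occur.

\begin{theorem}
\label{the:moduli}
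Every number field $K\subset\overline{\QQ}$ is the field of moduli of
\begin{itemize}
\setlength{\itemsep}{0pt}
\item infinitely many regular dessins of any given hyperbolic type, and
\item infinitely many Hurwitz curves.
\end{itemize}
\end{theorem}

Our construction resembles that of Hubard, Poto\v{c}nik and \v{S}parl \cite{HPS}. They write the generators of a rotary map in a wreath product over a dihedral group, with entries that are affine maps $j\mapsto\pm j+i$ of $\ZZ_m$, and they use the choice of entries to keep or destroy the mirror symmetry. We allow any finite group in place of the dihedral one, and any linear parts. This gives enough freedom to keep or destroy all outer symmetries at will (Proposition~\ref{pro:stab}). Both theorems follow by combining that proposition with the known results quoted as Theorems~\ref{the:csp} and~\ref{the:faithful}.

Two ingredients are borrowed. Abelian covers have been used to detect automorphisms in \cite{Jar,BER,EM,GJ}. Intersecting the subgroups in an orbit is Wilson's parallel product \cite{Wil}, which Herrlich \cite{Herr} used to obtain origamis with Veech group $\SL_2(\ZZ)$. Such an intersection may have unwanted symmetries, and the point of our construction is that it has none.

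\section{Origamis and dessins arising from groups}
\label{sec:groups}

This section translates both problems into questions about stabilisers of normal subgroups.

Let $\Delta$ be a free group of finite rank at least $2$ or a cocompact Fuchsian group, and let $P$ be its profinite completion. We identify each subgroup of finite index in $\Delta$ with its closure, which is an open subgroup of $P$. The two have the same homomorphisms to finite groups, all homomorphisms of profinite groups being continuous. An open subgroup $D$ is {\em smooth} if $D\cap\Delta$ is torsion-free. In that case $D\cap\Delta$ is free of rank at least $2$ or is the fundamental group of a closed orientable surface of genus at least $2$. It therefore has a presentation with at least two more generators than relators.

Let $\cA=\Aut(P)$, a group which contains $\Aut(\Delta)$. We call a subgroup {\em characteristic} if it is open and $\cA$-invariant. Since $P$ has finitely many open subgroups of each index, and some open subgroup is smooth, every open subgroup contains a smooth characteristic one. For a characteristic subgroup $C$, let $\cA_C$ be the kernel of the action of $\cA$ on $P/C$. For an open subgroup $D$, let $D(n)$ be the intersection of the kernels of all homomorphisms from $D$ to $\ZZ_n=\ZZ/n\ZZ$. If $D$ is smooth and characteristic, then so is $D(n)$.

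The following lemma is standard, and we include its short proof.

\begin{lemma}
\label{lem:three}
Let $D$ be a smooth characteristic subgroup of $P$. If $\alpha\in\cA$ acts trivially on $D/D(3)$, then $\alpha\in\cA_D$.
\end{lemma}

\begin{proof}
Put $V=D/D(3)$ and $B=D\cap\Delta$. We first show that $P/D=\Delta/B$ acts faithfully on $V$ by conjugation. Suppose that $g\in\Delta$ centralises $V$. On the free abelian group $B/[B,B]$ it induces an automorphism of finite order which is trivial modulo $3$, and hence trivial by Minkowski's lemma. Let $H=\langle B,g\rangle$ and $j=|H:B|$. Since $H^1(H,\QQ)$ is the space of $H$-invariants in $H^1(B,\QQ)$, the groups $H$ and $B$ have the same first Betti number $r$. If $\Delta$ is free, then $r\ge2$ and Schreier's formula gives $r-1=j(r-1)$. Otherwise $r\ge4$ and the Riemann--Hurwitz formula gives $r-2\ge j(r-2)$. In both cases $j=1$, that is, $g\in B$.

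Now let $g\in P$. For all $v\in V$ we have $\alpha(g)v\alpha(g)^{-1}=\alpha(gvg^{-1})=gvg^{-1}$. Thus $g^{-1}\alpha(g)$ centralises $V$ and so lies in $D$.
\end{proof}

Let $T=\RR^2/\ZZ^2$ and let $F=\langle x,y\rangle$ be the fundamental group of $T\setminus\{0\}$, which is free of rank $2$. Write $\bar\varphi\in\GL_2(\ZZ)$ for the action of $\varphi\in\Aut(F)$ on $F/[F,F]=\ZZ^2$. By Nielsen's theorem, the map $\varphi\mapsto\bar\varphi$ is onto with kernel $\Inn(F)$. So, up to an inner automorphism, $\varphi$ is induced by the linear map $\bar\varphi$ of $T$. In particular, it sends $[x,y]$ to a conjugate of $[x,y]^{\pm1}$.

A normal subgroup $N$ of finite index in $F$ determines a covering $\pi\colon\cO_N\to T$ branched at most over $0$. The surface $\cO_N$ is a regular origami with $|F:N|$ squares. Its cone angles all equal $2\pi k$, where $k$ is the order of $[x,y]$ in $F/N$. The next lemma is a form of Schmith\"usen's description of the Veech group \cite{Sch1}.

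\begin{lemma}
\label{lem:veech}
If $[x,y]\notin N$, then the extended Veech group of $\cO_N$ is $\{\bar\varphi\mid\varphi\in\Aut(F),\ \varphi(N)=N\}$.
\end{lemma}

\begin{proof}
Let $h$ be an affine homeomorphism with derivative $A$. All vertices are singular, so $h$ and $h^{-1}$ send the sides of the squares to segments between vertices. Hence $A\in\GL_2(\ZZ)$. The maps $\pi h$ and $A\pi$ have the same derivative and agree at the vertices, so they are equal, and $h$ is a lift of the linear map $A$ of $T$. Conversely, every lift of $A$ is affine. By covering space theory, $A$ lifts if and only if the outer automorphism of $F$ that it induces preserves $N$.
\end{proof}

We shall need two cases of the congruence subgroup property. Part (a) is due to Asada \cite{Asa}, with other proofs in \cite{BER,EM}. Part (b) is due to Boggi \cite{Bog1,Bog2}, the passage from punctured to closed surfaces resting on \cite{HM}. We use (b) only for the assertion about the cone angle $4\pi$.

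\begin{theorem}
\label{the:csp}
\begin{enumerate}
\item[{\rm (a)}] Every subgroup of finite index in $\Aut(F)$ contains the kernel of $\Aut(F)\to\Aut(F/J)$ for some $\Aut(F)$-invariant subgroup $J$ of finite index in $F$.
\item[{\rm (b)}] Let $Y$ be a closed orientable surface of genus $2$. Every subgroup of finite index in the mapping class group $\Mod(Y)$ contains the kernel of $\Mod(Y)\to\mathrm{Out}(\pi_1(Y)/J)$ for some $\Aut(\pi_1(Y))$-invariant subgroup $J$ of finite index in $\pi_1(Y)$.
\end{enumerate}
\end{theorem}

Finally, let $(a,b,c)$ be hyperbolic and let $\Delta=\langle x,y,z\mid x^a,y^b,z^c,xyz\rangle$. The isomorphism classes of regular dessins of this type correspond bijectively to the smooth open normal subgroups $N$ of $P$. We write $\cD_N$ for the dessin, whose curve is $\HH/(N\cap\Delta)$. The usual action of $G_\QQ$ on the profinite fundamental group of $\mathbb{P}^1\setminus\{0,1,\infty\}$ sends each of $x,y,z$ to a conjugate of one of its profinite powers. It therefore induces a homomorphism $\rho\colon G_\QQ\to\cA$. Each subgroup $\rho^{-1}(\cA_C)$ is open, and $\sigma\in G_\QQ$ fixes $\cD_N$ if and only if $\rho(\sigma)$ preserves $N$ (see \cite{GJ}).

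\begin{theorem}[\cite{GJ}]
\label{the:faithful}
The group $G_\QQ$ acts faithfully on the set of isomorphism classes of regular dessins of any given hyperbolic type.
\end{theorem}

\section{The wreath products $\AGL_1(p)\wr G$}
\label{sec:wreath}

Let $\Delta$ be any of the groups allowed in Section~\ref{sec:groups}, let $D$ be a smooth characteristic subgroup of $P$, and let $G=P/D$. Let $p$ be a prime and let $\AGL_1(p)$ be the group of invertible affine maps of $\FF_p$.

Choose coset representatives $t_1,\ldots,t_s$ for $D$, and for $g\in P$ write $gt_i=t_{g(i)}d_i$ with $d_i\in D$. A homomorphism $\theta\colon D\to\AGL_1(p)$ then gives an action of $P$ on $\{1,\ldots,s\}\times\FF_p$ by
\begin{equation}
\label{eq:wreath}
g(i,j)=\bigl(g(i),\,\theta(d_i)(j)\bigr).
\end{equation}
This represents $P$ in $\AGL_1(p)\wr G$. As in \cite{HPS}, each generator becomes a tuple of affine maps followed by a permutation of the coordinates. We show that the linear part of $\theta$ can be chosen freely, and that it can be recovered from the translations.

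Let $n\ge2$ divide $p-1$ and fix $\omega\in\FF_p^*$ of order $n$. Given $\chi\in\Hom(D,\ZZ_n)$, we say that a nonzero $f\in\Hom(D(n),\FF_p)$ has {\em weight} $\chi$ if
\begin{equation}
\label{eq:weight}
f(dud^{-1})=\omega^{\chi(d)}f(u)\quad\text{for all } d\in D \text{ and } u\in D(n).
\end{equation}
Since $f\ne0$ and $\omega$ has order $n$, the weight is determined by $f$. For $\alpha\in\cA$ we abbreviate $f\circ\alpha$ to $f\alpha$, and similarly for other homomorphisms.

\begin{lemma}
\label{lem:weight}
Let $\chi\in\Hom(D,\ZZ_n)$.
\begin{enumerate}
\item[{\rm (a)}] Some nonzero $f\in\Hom(D(n),\FF_p)$ has weight $\chi$.
\item[{\rm (b)}] If $f$ has weight $\chi$ and $\alpha\in\cA$, then $f\alpha$ has weight $\chi\alpha$.
\item[{\rm (c)}] If $f$ has weight $\chi$ and is a linear combination of homomorphisms of weights $\psi_1,\ldots,\psi_e$, then $\chi\in\{\psi_1,\ldots,\psi_e\}$.
\end{enumerate}
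\end{lemma}

\begin{proof}
Present $D\cap\Delta$ with generators $x_1,\ldots,x_r$ and at most $r-2$ relators. For a vector $(b_1,\ldots,b_r)\in\FF_p^r$, assign to $x_i$ the map
$$
j\mapsto\omega^{\chi(x_i)}j+b_i.
$$
Since $\chi$ is a homomorphism, each relator evaluates to a translation, and the amount of this translation is a linear form in the $b_i$. The vectors which define a homomorphism $\theta\colon D\to\AGL_1(p)$ thus form a subspace of dimension at least $2$. If the $r$ maps have a common fixed point $j_0$, then $b_i=(1-\omega^{\chi(x_i)})j_0$ for all $i$, and such vectors form a subspace of dimension at most $1$. We can therefore choose $\theta$ so that $\theta(D)$ fixes no point.

The order of $\theta(D)$ is then divisible by $p$, for otherwise the average of an orbit would be a fixed point. As $|D:D(n)|$ is prime to $p$, it follows that $\theta(D(n))\ne1$. Since $\chi$ vanishes on $D(n)$, each $u\in D(n)$ acts as a translation $j\mapsto j+f(u)$. The resulting homomorphism $f$ is nonzero. It satisfies \eqref{eq:weight}, because conjugation by an affine map multiplies a translation by the linear part of that map. This proves (a).

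For (b), replace $d$ and $u$ in \eqref{eq:weight} by $\alpha(d)$ and $\alpha(u)$. For (c), note that the homomorphisms of a given weight, together with $0$, form a common eigenspace for the action of $D$ on $\Hom(D(n),\FF_p)$. Different weights give different systems of eigenvalues, so the sum of these eigenspaces is direct.
\end{proof}

\section{Covers with a given stabiliser}
\label{sec:stab}

We now apply Lemma~\ref{lem:weight} twice. The first application produces a single homomorphism that detects the action of $\cA$ on a given finite quotient. The second stores a whole orbit of such homomorphisms in one normal subgroup.

Fix a smooth characteristic subgroup $C$ of $P$. Let $\chi_1,\ldots,\chi_k$ be all the nonzero homomorphisms $C\to\ZZ_3$, and choose distinct primes $p_1,\ldots,p_k$ congruent to $1$ modulo $3$. By Lemma~\ref{lem:weight}(a), applied with $(D,n,p)=(C,3,p_i)$, there is a homomorphism $f_i\colon C(3)\to\FF_{p_i}$ of weight $\chi_i$. Set
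\begin{equation}
\label{eq:lambda}
\begin{aligned}
m&=p_1p_2\cdots p_k,\qquad C_1=C(3),\qquad C_2=C_1(m),\\
\lambda&=(f_1,\ldots,f_k)\colon\ C_1\to\FF_{p_1}\times\cdots\times\FF_{p_k}=\ZZ_m.
\end{aligned}
\end{equation}

\begin{lemma}
\label{lem:rigid}
Let $\lambda$ be as in \eqref{eq:lambda}. If $\alpha\in\cA$ satisfies $\lambda\alpha=\lambda$, then $\alpha\in\cA_C$.
\end{lemma}

\begin{proof}
We have $f_i\alpha=f_i$ for each $i$. Comparing weights by Lemma~\ref{lem:weight}(b) gives $\chi_i\alpha=\chi_i$ for each $i$. Hence $\alpha$ acts trivially on $C/C(3)$, and Lemma~\ref{lem:three} applies.
\end{proof}

The stabiliser in $\cA$ of an open normal subgroup contains $\Inn(P)$ and one of the groups $\cA_C$. The following proposition shows that there is no other restriction.

\begin{proposition}
\label{pro:stab}
Let $C$ be a smooth characteristic subgroup of $P$, and let $\Sigma$ be a subgroup of $\cA$ containing $\cA_C$ and $\Inn(P)$. Then $P$ has open normal subgroups $N\le C$ of arbitrarily large index whose stabiliser in $\cA$ is exactly $\Sigma$.
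\end{proposition}

\begin{proof}
Let $m$, $C_1$, $C_2$ and $\lambda$ be as in \eqref{eq:lambda}, and let $\ell$ be any prime congruent to $1$ modulo $m$. By Lemma~\ref{lem:weight}(a), applied with $(D,n,p)=(C_1,m,\ell)$, there is a homomorphism $\mu\colon C_2\to\FF_\ell$ of weight $\lambda$. Define
$$
N=\bigcap_{\alpha\in\Sigma}\ker(\mu\alpha).
$$
In the language of Section~\ref{sec:wreath}, $N$ consists of the elements of $C_2$ that are trivial in the corresponding action \eqref{eq:wreath} and in all its twists by elements of $\Sigma$.

The space $\Hom(C_2,\FF_\ell)$ is finite, so $N$ is open. It is preserved by $\Sigma$, and it is normal in $P$ because $\Inn(P)\le\Sigma$. Since $\mu\ne0$, its index is divisible by $\ell$, which can be taken arbitrarily large.

Suppose that $\beta\in\cA$ preserves $N$. Then $\mu\beta$ vanishes on $N$. A linear form on the finite vector space $C_2/C_2(\ell)$ that vanishes on the common kernel of a set of forms lies in their span. So $\mu\beta$ is a linear combination of the $\mu\alpha$ with $\alpha\in\Sigma$. By Lemma~\ref{lem:weight}(b), $\mu\beta$ has weight $\lambda\beta$ and $\mu\alpha$ has weight $\lambda\alpha$. By Lemma~\ref{lem:weight}(c), we have $\lambda\beta=\lambda\alpha$ for some $\alpha\in\Sigma$. Lemma~\ref{lem:rigid} now gives $\beta\alpha^{-1}\in\cA_C\le\Sigma$, and therefore $\beta\in\Sigma$.
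\end{proof}

\section{Regular origamis}
\label{sec:origamis}

In this section $\Gamma$ is a subgroup of finite index in $\GL_2(\ZZ)$, and $\widetilde\Gamma$ is its preimage in $\Aut(F)$. We first answer Question~\ref{que:main} and then refine the construction to control the cone angle.

\subsection{The examples with unrestricted cone angle}

Here we take $\Delta=F$.

\begin{proposition}
\label{pro:free}
There are regular origamis with arbitrarily many squares whose extended Veech group is $\Gamma$.
\end{proposition}

\begin{proof}
By Theorem~\ref{the:csp}(a), applied to $\widetilde\Gamma$, there is a smooth characteristic subgroup $C$ of $P$ with the following property:
\begin{equation}
\label{eq:detect}
\text{every $\varphi\in\Aut(F)$ acting trivially on $P/C$ lies in $\widetilde\Gamma$.}
\end{equation}
This property passes to smaller characteristic subgroups, so we may assume that $[x,y]\notin C$.

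Let $\Sigma$ consist of those elements of $\cA$ that act on $P/C$ in the same way as some element of $\widetilde\Gamma$. This is a subgroup containing $\cA_C$. It also contains $\Inn(P)$, since $\Inn(F)\le\widetilde\Gamma$ and $F$ maps onto $P/C$. By \eqref{eq:detect}, an automorphism of $F$ induces an element of $\Sigma$ if and only if it lies in $\widetilde\Gamma$.

Take any subgroup provided by Proposition~\ref{pro:stab}, and let $N$ be its preimage in $F$. The stabiliser of $N$ in $\Aut(F)$ is $\widetilde\Gamma$, and $[x,y]\notin N$. By Lemma~\ref{lem:veech}, the extended Veech group of $\cO_N$ is $\Gamma$.
\end{proof}

\subsection{The examples with cone angle $4\pi$}

Now let $\Delta=\langle x,y\mid[x,y]^2\rangle$. This cocompact Fuchsian group is the fundamental group of the orbifold obtained from $T$ by making $0$ a point of order $2$. Every automorphism of $F$ induces one of $\Delta$, and hence one of $P$. We need to recover \eqref{eq:detect} in this setting.

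\begin{lemma}
\label{lem:orbifold}
For this group $\Delta$, some smooth characteristic subgroup $C$ of $P$ satisfies \eqref{eq:detect}.
\end{lemma}

\begin{proof}
The universal orbifold covering $\HH\to T$ factors through a covering $\HH\to\RR^2$, which is ramified with index $2$ over the points of $\ZZ^2$. Let $\cG$ be the group of all lifts to $\HH$ of the maps $v\mapsto Av+t$ with $A\in\GL_2(\ZZ)$ and $t\in\ZZ^2$. We call $A$ the derivative of such a lift. The elements with derivative $I$ form $\Delta$, and each $\varphi\in\Aut(F)$ acts on $\Delta$ as conjugation by some element of $\cG$ with derivative $\bar\varphi$. The elements with derivative $\pm I$ form a normal subgroup $\Lambda$ of $\cG$. It is the fundamental group of a sphere with orbifold points of orders $2,2,2,4$, so it too is a cocompact Fuchsian group.

We next produce a surface of genus $2$. Let $L=4\ZZ\times2\ZZ$, and let $R\le\Lambda$ consist of the lifts of the maps $v\mapsto\pm v+t$ with $t\in L$. The quotient $S=\HH/R$ is the sphere obtained from the torus $\RR^2/L$ by identifying $v$ with $-v$. Its orbifold points are the six images of the points of $\ZZ^2$. Four of them come from $\frac12L$ and have order $4$; we call them corners. The other two have order $2$. Let $Y\to S$ be the double covering branched over these six points, so that $Y$ has genus $2$. As all six orders are even, $Y=\HH/R_1$ for a subgroup $R_1$ of index $2$ in $R$. The group $\pi_1(Y)$ is the quotient of $R_1$ by the subgroup generated by its elements of finite order.

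By the Birman--Hilden theorem (see \cite[Section 9.4]{FM}), there is a homomorphism from $\Mod(Y)$ to the mapping class group of $S$ with its six marked points, under which a lift of a homeomorphism of $S$ goes to that homeomorphism. Let $M_0\le\Mod(Y)$ be the subgroup of finite index whose elements preserve the set of corners. Forgetting the other two points, lifting to $\RR^2/L$ and taking the action on homology gives a homomorphism
$$
\delta\colon M_0\to\SL(L)/\{\pm I\}.
$$
Let $\Gamma_0$ consist of the matrices in $\Gamma$ that preserve $L$ and are congruent to $I$ modulo $3$. Since $\SL(L)$ and $\SL_2(\ZZ)$ are commensurable, $\Gamma_0$ has finite index in $\SL(L)$. Hence $M=\delta^{-1}(\pm\Gamma_0)$ has finite index in $\Mod(Y)$. Let $J\le\pi_1(Y)$ be the subgroup that Theorem~\ref{the:csp}(b) provides for $M$, and let $J_1$ be its preimage in $R_1$.

Choose a smooth characteristic subgroup $D$ of the profinite completion of $\Lambda$ with $D\le J_1\cap\Delta(3)$. Then choose a smooth characteristic subgroup $C$ of $P$ with $C\le D(3)$. To verify \eqref{eq:detect}, suppose that $g\in\cG$ has derivative $A$ and centralises $\Delta/C$. We must show that $A\in\Gamma$.

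Since $g$ centralises $\Delta/\Delta(3)$, we have $A\equiv I\pmod 3$, and in particular $\det A=1$. Since $g$ centralises $D/D(3)$, Lemma~\ref{lem:three}, applied to $\Lambda$, shows that $g$ centralises $\Lambda/D$. Consequently $g$ normalises $R$, $R_1$ and $J_1$, and it centralises $R_1/J_1$. It thus induces an orientation-preserving homeomorphism of $Y$ whose outer action on $\pi_1(Y)/J$ is trivial. The class of this homeomorphism lies in $M$. It covers the homeomorphism of $S$ induced by a map $v\mapsto Av+t$, so its image under $\delta$ is $\pm A$. Therefore $A$ or $-A$ lies in $\Gamma_0$. As $-A\not\equiv I\pmod 3$, we conclude that $A\in\Gamma_0\le\Gamma$.
\end{proof}

\begin{proposition}
\label{pro:fourpi}
There are regular origamis with cone angle $4\pi$ and arbitrarily many squares whose extended Veech group is $\Gamma$.
\end{proposition}

\begin{proof}
Take $C$ from Lemma~\ref{lem:orbifold} and define $\Sigma$ as in the proof of Proposition~\ref{pro:free}. Take any subgroup provided by Proposition~\ref{pro:stab}, and let $N$ be its preimage in $F$. As before, the stabiliser of $N$ in $\Aut(F)$ is $\widetilde\Gamma$. Since $C$ is smooth, $[x,y]$ has order exactly $2$ in $F/N$. So $\cO_N$ has cone angle $4\pi$, and its extended Veech group is $\Gamma$ by Lemma~\ref{lem:veech}.
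\end{proof}

\section{Regular dessins}
\label{sec:dessins}

Let $\Delta$ be the triangle group of a hyperbolic type $(a,b,c)$, and let $\rho$ be as in Section~\ref{sec:groups}. Let $K$ be a number field and put $G_K=\mathrm{Gal}(\overline{\QQ}/K)$. For a smooth characteristic subgroup $C$ of $P$, set
\begin{equation}
\label{eq:EC}
E_C=\rho^{-1}\bigl(\cA_C\,\Inn(P)\bigr).
\end{equation}

\begin{lemma}
\label{lem:compact}
One of the groups $E_C$ defined in \eqref{eq:EC} is contained in $G_K$.
\end{lemma}

\begin{proof}
Each $E_C$ contains $\rho^{-1}(\cA_C)$, so it is open and therefore closed. It fixes every dessin $\cD_N$ with $C\le N$. By Theorem~\ref{the:faithful}, the intersection of all the $E_C$ is trivial. The set $G_\QQ\setminus G_K$ is compact, so it is disjoint from the intersection of finitely many of them. It remains to take a smooth characteristic subgroup contained in the finitely many subgroups $C$ involved.
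\end{proof}

\begin{proposition}
\label{pro:dessins}
There are regular dessins of type $(a,b,c)$ and arbitrarily large genus whose field of moduli is $K$. If the type is $(2,3,7)$, then their curves also have field of moduli $K$.
\end{proposition}

\begin{proof}
Choose $C$ with $E_C\le G_K$ by Lemma~\ref{lem:compact}. Let $\Sigma=\cA_C\,\Inn(P)\,\rho(G_K)$, which is a group because the first two factors are normal in $\cA$. Then $\rho^{-1}(\Sigma)=E_CG_K=G_K$. Each subgroup $N$ provided by Proposition~\ref{pro:stab} is smooth, and the stabiliser of $\cD_N$ in $G_\QQ$ is $\rho^{-1}(\Sigma)$. So $\cD_N$ has field of moduli $K$, and its genus grows with the index of $N$.

Now let the type be $(2,3,7)$. It is enough to show that a dessin of this type is determined by its curve. Suppose that $N$ and $N'$ are torsion-free normal subgroups of finite index in $\Delta$ with $\HH/N\cong\HH/N'$. Then $N'=hNh^{-1}$ for some $h\in\mathrm{PSL}_2(\RR)$. The normalisers of $N$, $N'$ and $\Delta$ in $\mathrm{PSL}_2(\RR)$ are Fuchsian groups containing $\Delta$. Since $\Delta$ is a maximal Fuchsian group, all three equal $\Delta$. Hence $h$ normalises $\Delta$, so $h\in\Delta$ and $N'=N$.
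\end{proof}

\section{Proofs of the main theorems and concluding remarks}
\label{sec:concluding}

Propositions~\ref{pro:free} and~\ref{pro:fourpi} give Theorem~\ref{the:veech}. For the count of translations, note that a regular origami with $s$ squares and cone angle $4\pi$ has $2s$ edges and $s/2$ vertices, so $s=4g-4$ by Euler's formula. Theorem~\ref{the:moduli} is contained in Proposition~\ref{pro:dessins}.

We end with three remarks.

\begin{enumerate}
\item
Gutkin and Judge \cite{GuJ} showed that a closed translation surface whose Veech group is an arithmetic lattice is affinely equivalent to an origami. The Veech group then preserves the lattice of periods, so it is conjugate to a subgroup of $\SL_2(\ZZ)$. Theorem~\ref{the:veech} supplies the converse. Thus an arithmetic lattice in $\SL_2(\RR)$ is the Veech group of a closed translation surface if and only if it is conjugate to a subgroup of $\SL_2(\ZZ)$. We do not know whether every subgroup of finite index in a non-arithmetic Veech group is again a Veech group.

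\item
Complex conjugation takes an orientable rotary map to its mirror image. The maps in Theorem~\ref{the:moduli} are therefore reflexible if $K\subset\RR$ and chiral otherwise. In particular, the case $K=\QQ(i)$ recovers the existence of chiral maps of every hyperbolic type, proved in \cite{CHNS}.

\item
Our examples are very large, since they are reached through three successive abelian coverings. It would be interesting to estimate the least genus of an origami with a given Veech group in terms of the index of that group, and the least genus of a Hurwitz curve with a given field of moduli.
\end{enumerate}

\begin{thebibliography}{99}
\setlength{\itemsep}{0pt}

\bibitem{Asa} M.~Asada, The faithfulness of the monodromy representations associated with certain families of algebraic curves, {\em J. Pure Appl. Algebra} 159 (2001), 123--147.

\bibitem{Bog1} M.~Boggi, The congruence subgroup property for the hyperelliptic modular group: the open surface case, {\em Hiroshima Math. J.} 39 (2009), 351--362.

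\bibitem{Bog2} M.~Boggi, On the procongruence completion of the Teichm\"uller modular group, {\em Trans. Amer. Math. Soc.} 366 (2014), 5185--5221.

\bibitem{BER} K.-U.~Bux, M.~Ershov and A.~Rapinchuk, The congruence subgroup property for $\Aut\,F_2$: a group-theoretic proof of Asada's theorem, {\em Groups Geom. Dyn.} 5 (2011), 327--353.

\bibitem{CHNS} M.~Conder, V.~Huc\'ikov\'a, R.~Nedela and J.~\v{S}ir\'a\v{n}, Chiral maps of any given hyperbolic type, {\em Bull. London Math. Soc.} 48 (2016), 38--52.

\bibitem{EM} J.~S.~Ellenberg and D.~B.~McReynolds, Arithmetic Veech sublattices of $\SL(2,\ZZ)$, {\em Duke Math. J.} 161 (2012), 415--429.

\bibitem{FM} B.~Farb and D.~Margalit, {\em A Primer on Mapping Class Groups}, Princeton University Press, 2012.

\bibitem{GJ} G.~Gonz\'alez-Diez and A.~Jaikin-Zapirain, The absolute Galois group acts faithfully on regular dessins and on Beauville surfaces, {\em Proc. London Math. Soc.} 111 (2015), 775--796.

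\bibitem{GuJ} E.~Gutkin and C.~Judge, Affine mappings of translation surfaces: geometry and arithmetic, {\em Duke Math. J.} 103 (2000), 191--213.

\bibitem{Her} M.~Herrad\'on Cueto, An explicit quasiplatonic curve with non-abelian moduli field, {\em Rev. Mat. Complut.} 29 (2016), 725--739.

\bibitem{Herr} F.~Herrlich, Teichm\"uller curves defined by characteristic origamis, {\em Contemp. Math.} 397 (2006), 133--144.

\bibitem{HQ} R.~A.~Hidalgo and S.~Quispe, Regular dessins d'enfants with field of moduli $\QQ(\sqrt[p]{2})$, {\em Ars Math. Contemp.} 13 (2017), 323--330.

\bibitem{HM} Y.~Hoshi and S.~Mochizuki, On the combinatorial anabelian geometry of nodally nondegenerate outer representations, {\em Hiroshima Math. J.} 41 (2011), 275--342.

\bibitem{HPS} I.~Hubard, P.~Poto\v{c}nik and P.~\v{S}parl, An infinite family of simple graphs underlying chiral, orientable reflexible and non-orientable rotary maps, arXiv preprint, 2025.

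\bibitem{HMSZ} P.~Hubert, H.~Masur, T.~Schmidt and A.~Zorich, Problems on billiards, flat surfaces and translation surfaces, {\em Proc. Sympos. Pure Math.} 74 (2006), 233--243.

\bibitem{Jar} M.~Jarden, Normal automorphisms of free profinite groups, {\em J. Algebra} 62 (1980), 118--123.

\bibitem{JW} G.~A.~Jones and J.~Wolfart, {\em Dessins d'Enfants on Riemann Surfaces}, Springer, 2016.

\bibitem{Kuc} R.~A.~Kucharczyk, Jarden's property and Hurwitz curves, arXiv preprint, 2014.

\bibitem{SW1} J.-C.~Schlage-Puchta and G.~Weitze-Schmith\"usen, Finite translation surfaces with maximal number of translations, {\em Israel J. Math.} 217 (2017), 1--15.

\bibitem{SW2} J.-C.~Schlage-Puchta and G.~Weitze-Schmith\"usen, Totally non congruence Veech groups, {\em Groups Geom. Dyn.} 17 (2023).

\bibitem{Sch1} G.~Schmith\"usen, An algorithm for finding the Veech group of an origami, {\em Experiment. Math.} 13 (2004), 459--472.

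\bibitem{Sch2} G.~Schmith\"usen, {\em Veech Groups of Origamis}, PhD thesis, Universit\"at Karlsruhe, 2005.

\bibitem{Wil} S.~E.~Wilson, Parallel products in groups and maps, {\em J. Algebra} 167 (1994), 539--546.

\end{thebibliography}

\end{document}
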